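\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{hyperref}

\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\topa}{top}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\rder}{\mathbf{R}}

\theoremstyle{definition}
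\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Derived McKay embeddings for arbitrary finite groups\\ via pure-sheaf transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be any finite subgroup of $\GL(U)$ and let $V=U\oplus U^\vee$. The symplectic quotient $V/G$ almost never has a crepant resolution. We show that it always has a projective resolution $Y$ with a fully faithful functor $D^G(V)\to D(Y)$, given by a flat family of $G$-constellations on $Y$. Equivalently, $Y$ carries a vector bundle with endomorphism algebra $\C[V]\rtimes G$ and no higher self-extensions. The same holds for $V=U\oplus U$ whenever $G\subset\SL(U)$, and for every symplectic representation of a group of odd order. This proves, for these singularities and all sufficiently high resolutions, the embedding predicted by Bondal and Orlov. The proof uses no classification of groups and applies to non-linear actions as well.
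\end{abstract}

\section{Introduction}\label{section-intro}

For a finite subgroup $G$ of $\SL_2(\C)$, McKay \cite{McK80} matched the nontrivial irreducible representations of $G$ with the exceptional curves on the minimal resolution of $\C^2/G$. Gonzalez-Sprinberg and Verdier \cite{GSV83} explained the matching by an isomorphism in $K$-theory, and Kapranov and Vasserot \cite{KV00} by an equivalence of derived categories. The expected statement in higher dimensions goes back to Reid \cite{Rei97}. We write $D(Y)$ and $D^G(V)$ for the bounded derived categories of coherent sheaves and of $G$-equivariant coherent sheaves.

\begin{conjecture}\label{conj-mckay}
If $G\subset\SL(V)$ is finite and $Y\to V/G$ is a crepant resolution, then $D(Y)\simeq D^G(V)$.
\end{conjecture}

The principal known cases, for projective $Y$, are:
\begin{enumerate}
\item $\dim V\le 3$ (\cite{BKR01}, \cite{CI04}, \cite{Yam22});
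\item $G$ abelian (\cite{Kaw05}, \cite{Kaw16});
\item $G\subset\Sp(V)$ (\cite{BK04}).
\end{enumerate}

For most groups the conjecture says nothing, because there is no crepant resolution. Take $G\subset\GL(U)$ and $V=U\oplus U^\vee$. Then $V/G$ has a projective crepant resolution only if $G$ is a reflection group whose irreducible factors are symmetric groups, wreath products $G(m,1,n)$, or the group $G_4$ (\cite{Kal03}, \cite{GK04}, \cite{Bel09}).

Bondal and Orlov (\cite{BO02}, \S5) proposed a form of the correspondence which needs no crepant resolution: $D^G(V)$ should be minimal among the resolutions of $V/G$. For resolutions by varieties this reads as follows.

\begin{conjecture}\label{conj-minimal}
Let $G\subset\SL(V)$ be finite. Then $D^G(V)$ embeds fully faithfully in $D(Y)$ for every resolution $Y\to V/G$.
\end{conjecture}

Already the existence of one such $Y$ is a problem. It is known in the cases listed above. Kawamata's toric theory \cite{Kaw05}, \cite{Kaw16} gives it for all abelian $G$, and Krug, Ploog and Sosna \cite{KPS18} describe the embedding explicitly for cyclic groups acting by scalars on the normal bundle of their fixed locus. For general orbifolds, Bergh, Lunts and Schn\"urer \cite{BLS16} construct embeddings into derived categories of smooth varieties, but these varieties are not birational to the orbifold. Nor can one appeal to a general principle: Zhang and Zhang \cite{ZZ26} have shown that an inequality between canonical divisors need not induce an embedding of derived categories.

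We look for embeddings of the kind singled out by Logvinenko \cite{Log08}, namely those defined by a \emph{gnat-family}. This is a flat family $\cF$ of $G$-constellations on $Y$ whose fibre at $y$ is supported on the $G$-orbit lying under $y$. Its integral transform $\Phi_\cF\colon D(Y)\to D^G(V)$ takes point sheaves to pure sheaves. Throughout, a \emph{resolution} is a projective birational morphism from a smooth variety.

\begin{theorem}\label{theorem-main}
Let $G$ be a finite group and $U$ a faithful representation of $G$. Let $V=U\oplus U'$, where $U'$ is either $U^\vee$ or any faithful representation with trivial determinant. Then there exist a resolution $Y\to V/G$ and a gnat-family $\cF$ on $Y$ such that $\Phi_\cF$ has a fully faithful left adjoint. Thus there is a semiorthogonal decomposition
\[
D(Y)=\langle\,\ker\Phi_\cF,\;D^G(V)\,\rangle .
\]
The same is true of every resolution which dominates $Y$.
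\end{theorem}

Regarded as a vector bundle on $Y$, the family has the regular representation for its fibres and satisfies
\begin{equation}\label{eqn-procesi}
\End_Y(\cF)=\C[V]\rtimes G,\qquad \Ext^i_Y(\cF,\cF)=0\quad(i>0).
\end{equation}
On a symplectic resolution these are the defining properties of a Procesi bundle (\cite{Hai01}, \cite{BK04}, \cite{Los14}). So such bundles exist for every finite subgroup of $\GL(U)$, in particular for every complex reflection group, once the resolution is not required to be symplectic.

If $G\subset\SL(V)$, then on the open set where $Y$ is crepant the family is simple and orthogonal in all degrees, as it would be for an equivalence (Prop.~\ref{prps-crepant-locus}). This open set meets every divisor which the classical correspondence attaches to a conjugacy class of $G$.

Theorem~\ref{theorem-main} follows from a criterion for actions on arbitrary smooth varieties. Let $g$ be a linear map of finite order, with eigenvalues $e^{2\pi i\alpha_j}$, $0\le\alpha_j<1$. We call the $\alpha_j$ the \emph{angles} of $g$ and set
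\[
\age(g)=\sum_j\alpha_j,\qquad \topa(g)=\max_j\alpha_j .
\]
Both are zero on the zero vector space.

\begin{theorem}\label{theorem-global}
Let a finite group $G$ act on smooth connected quasi-projective varieties $M,B_1,\dots,B_k$, where $k\ge0$, and let $f\colon M\to B=B_1\times\dots\times B_k$ be a smooth equivariant morphism with components $f_j$ and relative tangent bundle $T_f$. Assume that $[G,G]$ acts faithfully on $B$, and that
\begin{equation}\label{eqn-criterion}
\sum_{j=1}^k\topa\bigl(g\,|\,T_{f_j(x)}B_j\bigr)+\age\bigl(g\,|\,T_{f,x}\bigr)\ \ge\ 1
\end{equation}
for all $x\in M$ and all $g\ne1$ fixing $x$. Then there exist a resolution $Y\to M/G$ and a fully faithful functor $D^G(M)\to D(Y)$ which takes vector bundles to vector bundles of the same rank.
\end{theorem}

For example, the theorem applies to the cotangent bundle $M=T^\vee B$ of any smooth quasi-projective variety $B$ with a faithful action of $G$. In the linear case it gives the following further results.

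\begin{corollary}\label{cor-cases}
The conclusion of Theorem~\ref{theorem-main} holds for a finite subgroup $G\subset\GL(V)$ in each of the following cases:
\begin{enumerate}
\item $G\subset\Sp(V)$ and no irreducible representation of symplectic type occurs in $V$ with multiplicity exactly one; this includes all subgroups of $\Sp(V)$ of odd order;
\item $G$ is non-abelian simple and $V$ has at least two nontrivial irreducible constituents, counted with multiplicity;
\item $G$ is abelian and $\age(g)\ge1$ for all $g\ne1$.
\end{enumerate}
\end{corollary}

The inequality in the last case is the Reid--Tai condition. It is necessary for the conclusion, whatever the group (Prop.~\ref{prps-necessity}).

These results do not settle either conjecture in full. We prove no new case of Conjecture~\ref{conj-mckay}. We obtain Conjecture~\ref{conj-minimal} only for sufficiently high resolutions, and our criterion does not reach irreducible representations of non-abelian groups. Also, $Y\to V/G$ need not be an isomorphism over the whole smooth locus.

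The proof has two parts. In Section~\ref{section-torus} we treat orbifolds which are quotients by a torus. We make the weighted blow-up determined by an element of least age, and remove the stabiliser along the exceptional divisor. Minimality of the age preserves the Reid--Tai condition, and this condition makes each step fully faithful. The cohomology calculation for one step is that of \cite{Kaw05}, or of the window theorem of \cite{HL15}. The rounding of characters along star subdivisions is used for $G$-constellations in \cite{Jun16}, and we present weighted blow-ups as in \cite{ATW24}.

In Section~\ref{section-abelianisation} we make the stabilisers abelian by blow-ups, following Batyrev \cite{Bat00}, Bergh \cite{Ber17} and Bergh and Rydh \cite{BR19}. Applied to $V$ itself, this procedure can destroy the Reid--Tai condition (Section~\ref{subsection-second-summand}), so the two parts cannot simply be composed. The main observation of this paper is that the loss is bounded: the age of an element never falls below its largest original angle. We therefore blow up $U$ alone. An angle $\alpha$ then survives on the blow-up of $U$, and the untouched summand $U^\vee$ supplies the angle $1-\alpha$.

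The theorems are proved in Section~\ref{section-main}, and Section~\ref{section-example} works out an example.

\section{Pure transforms of torus quotients}\label{section-torus}

We work over $\C$, and points are closed points. By an \emph{orbifold} we mean a stack $\cX=[P/\Gamma]$ of the following kind. The variety $P$ is smooth and connected, $\Gamma$ is a finite group or a torus acting faithfully with finite stabilisers, and there is a good geometric quotient $\epsilon\colon P\to X$ with $X$ quasi-projective. In particular $\epsilon$ is affine and the generic stabiliser is trivial. If $\Gamma$ is a torus we call $\cX$ a \emph{torus quotient}.

We say that $\cX$ satisfies the \emph{Reid--Tai condition} if $\age(g\,|\,T_pP)\ge1$ for all $p\in P$ and all $g\neq1$ fixing $p$. A stabiliser acts trivially on the tangent space of the orbit, so this depends only on the stack.

A vector bundle on $\cX$ is an equivariant vector bundle on $P$. For two of them, $\sHom(\cV,\cW)$ denotes the coherent sheaf on $X$ of equivariant homomorphisms. Its cohomology groups are the groups $\Ext^i_\cX(\cV,\cW)$.

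\begin{definition}\label{defn-pure}
Let $\cX$ and $\cX'$ be orbifolds and $\pi\colon X'\to X$ a projective birational morphism. A \emph{pure transform} from $\cX$ to $\cX'$ assigns to every open $O\subset X$ an exact $\cO(O)$-linear functor $\Theta$ from vector bundles on $\cX|_O$ to vector bundles on $\cX'|_{\pi^{-1}O}$, compatibly with restriction. We require that:
\begin{enumerate}
\item over some dense open set, on which $\pi$ is an isomorphism and all stabilisers are trivial, $\Theta$ is the identity;
\item for all $\cV$ and $\cW$ the natural map
\begin{equation}\label{eqn-pure}
\sHom(\cV,\cW)\longrightarrow\rder\pi_*\sHom(\Theta\cV,\Theta\cW)
\end{equation}
is an isomorphism.
\end{enumerate}
\end{definition}

A composition of pure transforms is a pure transform. If $\beta\colon\widetilde M\to M$ is an equivariant projective birational morphism of smooth varieties with faithful actions of a finite group $G$, then $\beta^*$ is a pure transform from $[M/G]$ to $[\widetilde M/G]$, because $\rder\beta_*\cO=\cO$.

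\begin{theorem}\label{theorem-torus}
Let $\cX$ be a torus quotient satisfying the Reid--Tai condition. Then there exist a resolution $Y\to X$ and a pure transform from $\cX$ to $Y$.
\end{theorem}

\subsection{The blow-up of a sector}\label{subsection-blowup}

Let $\cX=[P/T]$ be a torus quotient. A \emph{sector} is a pair $(z,C)$, where $1\ne z\in T$ and $C$ is a connected component of the fixed locus $P^z$. There are finitely many sectors. The subvariety $C$ is smooth, closed and $T$-stable, so it is the preimage of a closed subset of $X$. The age of $z$ is constant along $C$, and we call it the age of the sector.

Fix a sector $(z,C)$. Let $r$ be the order of $z$ and $\zeta=e^{2\pi i/r}$. Take an affine open subset of $X$ whose preimage $\Spec A$ meets no component of $P^z$ other than $C$. For $0<b<r$ put
\[
A_b=\{\varphi\in A\mid \varphi(zp)=\zeta^b\varphi(p)\text{ for all }p\}.
\]
For $l>0$ let $I_l\subset A$ be the ideal generated by the products $\varphi_1\cdots\varphi_m$ with $\varphi_i\in A_{b_i}$ and $\sum b_i\ge l$. For $l\le0$ let $I_l=A$. The ideal $I_1$ defines $C$, and $I_l\supset I_1^{\,l}$ for $l>0$. So these ideals glue with the unit ideal on $P\setminus C$ to $T$-stable ideal sheaves $I_l$ on $P$. Set
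\[
\cA=\bigoplus_{l\in\Z}I_l\,u^{-l}\ \subset\ \cO_P[u,u^{-1}],
\]
and let $\widetilde P\subset\Spec_P\cA$ be the complement of the common zero locus of the summands with $l>0$.

The group $T\times\C^*$ acts on $\widetilde P$. On the open set $\{u\ne0\}=(P\setminus C)\times\C^*$ the action is $(h,\tau)(p,u)=(hp,\tau u)$. Let $\mu$ be the subgroup of order $r$ generated by $(z,\zeta)$, and define
\[
P'=\widetilde P/\mu,\qquad T'=(T\times\C^*)/\mu,\qquad \cX'=[P'/T'].
\]
We call $\cX'$ the \emph{blow-up of the sector}. Away from $C$ it coincides with $\cX$.

We now describe it near a point $p\in C$ with stabiliser $H$. By Luna's slice theorem \cite{Lun73}, \'etale locally on $X$ the stack $\cX$ is $[N/H]$, where $N$ is the normal space to the orbit of $p$. After shrinking, $C$ corresponds to $N^z$, and any given vector bundle is a direct sum of line bundles $\cO\otimes\chi$ for characters $\chi$ of $H$. Our constructions commute with \'etale base change on $X$, so we may compute on $[N/H]$.

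Choose coordinates $x_1,\dots,x_n$ on $N$ which diagonalise $H$, and write
\[
z=\diag(\zeta^{a_1},\dots,\zeta^{a_n}),\qquad 0\le a_i<r .
\]
A monomial $x^c$ in $A_b$ has $a\cdot c\equiv b \pmod r$, hence $a\cdot c\ge b$. It follows that $I_l$ is spanned by the monomials with $a\cdot c\ge l$. Therefore
\[
\cA=\C[y_1,\dots,y_n,u],\qquad x_i=u^{a_i}y_i .
\]
Put $\lambda(\tau)=\diag(\tau^{a_i})$. An element $(h,\tau)\in H\times\C^*$ acts by
\[
(y,u)\longmapsto(h\lambda(\tau)^{-1}y,\ \tau u).
\]
In particular $(z,\zeta)$ fixes $y$ and multiplies $u$ by $\zeta$. So the local model of $\cX'$ is
\begin{equation}\label{eqn-local-model}
\bigl[\bigl((N\setminus N^z)\times\C\bigr)\big/K\bigr],\qquad K=(H\times\C^*)/\mu,
\end{equation}
with coordinates $y_1,\dots,y_n$ and $s=u^r$.

This shows that $P'$ is smooth and that the torus $T'$ acts with finite stabilisers. A power of each $y_i$ is $H$-invariant, so $\widetilde P$ is covered by the non-vanishing loci of $T$-invariant local sections of the summands $I_lu^{-l}$ with $l>0$. Hence
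\[
X'=\Proj_X\bigoplus_{l\ge0}(\epsilon_*I_l)^T
\]
is a good quotient of $P'$, and it is geometric since the stabilisers are finite. Thus $\cX'$ is again a torus quotient, and $\pi\colon X'\to X$ is projective and birational.

\subsection{Rounding vector bundles}

Let $\sigma\colon\widetilde P\to P$ and $q\colon\widetilde P\to P'$ be the projections. For a vector bundle $\cV$ on $\cX$ define
\begin{equation}\label{eqn-theta}
\Theta\cV=(q_*\sigma^*\cV)^\mu .
\end{equation}

\begin{lemma}\label{lemma-rounding}
If the sector has age at least $1$, then $\Theta$ is a pure transform from $\cX$ to $\cX'$.
\end{lemma}

\begin{proof}
The functor is exact, linear and local over $X$, and it is the identity away from $C$. The remaining properties can be checked in the local model, on line bundles.

Let $e$ be a generator of $\cO\otimes\chi$ on which $H$ acts by $\chi$, and write $\chi(z)=\zeta^j$ with $0\le j<r$. The element $(z,\zeta)$ acts on the section $u^me$ by $\zeta^{j-m}$. So $\Theta(\cO\otimes\chi)$ is the line bundle generated by $u^je$.

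Let $\chi'$, $e'$, $j'$ be a second such triple and put $\delta=j'-j$, so that
\[
-r<\delta<r .
\]
The homomorphisms between the two transforms are generated by $u^\delta e'e^{-1}$. Grade functions by $\deg y_i=a_i$ and $\deg u=-1$, so that $\deg s=-r$. The right-hand side of \eqref{eqn-pure} is computed by the $H$-invariant part of
\begin{equation}\label{eqn-cohomology}
\rder\Gamma\bigl((N\setminus N^z)\times\C,\ \cO\bigr)_\delta\cdot u^\delta e'e^{-1}.
\end{equation}

The local cohomology of $\C[y,s]$ along $N^z\times\C$ is spanned by Laurent monomials in which each $y_i$ with $a_i>0$ has a negative exponent and the other variables have non-negative exponents. Their degrees are at most
\[
-\sum_i a_i=-r\age(z)\le-r<\delta .
\]
So \eqref{eqn-cohomology} equals $\C[y,s]_\delta\cdot u^\delta e'e^{-1}$, placed in cohomological degree zero.

A monomial $y^cs^m$ has degree $\delta$ when $a\cdot c=\delta+rm$, and then $y^cs^mu^\delta=x^c$. We obtain in this way every $x^c$ with $a\cdot c\equiv\delta\pmod r$, because $a\cdot c\ge0>\delta-r$ forces $m\ge0$. These are exactly the monomials for which $x^ce'e^{-1}$ is $z$-invariant. Taking $H$-invariants gives $(\C[x]\,e'e^{-1})^H$, which is the left-hand side of \eqref{eqn-pure}. This identification is the natural map, since both are the identity where $s\ne0$.
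\end{proof}

\subsection{Sectors of least age}

\begin{lemma}\label{lemma-least-age}
Let $\cX'$ be the blow-up of a sector $(z,C)$.
\begin{enumerate}
\item A point of $\cX'$ lying over $p\in C$ has a stabiliser of smaller order than that of $p$.
\item If $\cX$ satisfies the Reid--Tai condition and $(z,C)$ has the least age of all sectors, then $\cX'$ satisfies the Reid--Tai condition.
\end{enumerate}
\end{lemma}

\begin{proof}
In the model \eqref{eqn-local-model} a point over $p$ has the form $(v,0)$, where $v_i\neq0$ for some $i$ with $a_i>0$. Fix such an $i$. If $(h,\tau)$ fixes this point, then $hv=\lambda(\tau)v$, so $\tau$ is a root of unity. Hence each element $\kappa\in K$ of the stabiliser has a unique representative
\[
(h,\,e^{2\pi it/r}),\qquad 0\le t<1 .
\]

The angle of $h$ on the $i$-th coordinate is $ta_i/r$. So $h$ determines $t$, and $h\ne z$. Thus $\kappa\mapsto h$ is an injective map from the stabiliser to $H\setminus\{z\}$, which proves the first claim.

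For the second claim only points over $C$ need to be considered. Let $\gamma_1,\dots,\gamma_n$ be the angles of $\kappa$ on the coordinates $y$, and let $d=\sum\gamma_m$. The angle on $s$ is $t$, so $\age(\kappa)=t+d$. Suppose that $t+d<1$. Then all the numbers $\gamma_m+ta_m/r$ lie in $[0,1)$, so they are the angles of $h$. Since $\age(z)\ge1$, we get
\[
\age(h)=d+t\age(z)\le(d+t)\age(z)<\age(z).
\]
By minimality $h=1$. Then $\age(h)=0$ gives $t=0$, and so $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-torus}]
As long as there is a sector, blow up one of least age. By Lemma~\ref{lemma-least-age} the Reid--Tai condition persists, so by Lemma~\ref{lemma-rounding} each step comes with a pure transform.

To see that the process stops, let $n_j$ be the number of connected components of the locus in $X$ where the stabiliser has order $j$. Let $m$ be the largest order of a stabiliser on $C$. Near a point of $C$ with stabiliser $H$ of order $m$, the locus of order $m$ is $N^H$, which lies in $N^z$. So the image of $C$ contains a connected component of this locus, and is disjoint from the components which it does not contain. All points over $C$ have stabilisers of order less than $m$. Hence the step lowers $n_m$ and leaves $n_j$ unchanged for $j>m$. The finitely supported sequence $(n_j)$ therefore decreases in the lexicographic order read from the largest index, which is a well-ordering.

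At the end the torus acts freely, so the orbifold is a smooth variety $Y$. The composition of the steps is the required pure transform.
\end{proof}

\section{Abelianisation and the largest angle}\label{section-abelianisation}

The construction in the next proof, and property (a), are the divisorialification of \cite{Ber17} and \cite{BR19}; see also \cite{Bat00}. What we need in addition is the estimate (b).

\begin{proposition}\label{prps-largest-angle}
Let a finite group $G$ act on a smooth connected quasi-projective variety $B$. There exist an equivariant projective birational morphism $\beta\colon\widetilde B\to B$, with $\widetilde B$ smooth, and equivariant line bundles $L_1,\dots,L_m$ on $\widetilde B$, such that for every $w\in\widetilde B$ and $g\in G_w$:
\begin{enumerate}
\item[(a)] if $g$ acts trivially on all the fibres $L_i|_w$, then $g$ acts trivially on $B$;
\item[(b)] $\age(g\,|\,T_w\widetilde B)\ge\topa(g\,|\,T_{\beta(w)}B)$.
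\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $G$ acts faithfully. We construct inductively smooth equivariant models $\beta\colon W\to B$ with smooth $G$-stable divisors $E_1,\dots,E_m$, possibly disconnected, which have normal crossings. The line bundles will be $L_i=\cO(E_i)$.

For $w\in W$ let $T_w^0\subset T_wW$ be the intersection of the tangent spaces of those $E_i$ which contain $w$. As a representation of $G_w$,
\begin{equation}\label{eqn-tangent}
T_wW\simeq T^0_w\oplus\bigoplus_{E_i\ni w}L_i|_w .
\end{equation}
We maintain the following property.

\medskip
\noindent$(\ast)$ \emph{For $g\in G_w$, every eigenvalue of $g$ on $T_{\beta(w)}B$ is a product of eigenvalues of $g$ on the summands of \eqref{eqn-tangent}, with at most one factor taken from each summand.}
\medskip

\noindent It holds at the start, when $W=B$ and there are no divisors.

Let $K_w$ be the kernel of the action of $G_w$ on $\bigoplus_iL_i|_w$, and let $c$ be the maximum of $|K_w|$ over $W$. If $c=1$ we stop. Otherwise let $Z$ be the set of points with $|K_w|=c$.

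In an analytic neighbourhood of any point $w$ the action of $G_w$ is linear, so the fixed locus of each element is connected there. The character by which an element acts on $L_i$ is constant along that locus. Hence $K_{w'}=K_w\cap G_{w'}$ for $w'$ near $w$. It follows that $Z$ is closed, and that near $w\in Z$ it equals the fixed locus $W^{K_w}$. So $Z$ is a smooth $G$-stable subvariety, and $Z\ne W$ by faithfulness.

For $w\in Z$ write $T_wW=T_wZ\oplus N$, where $N$ is the sum of the nontrivial isotypic components for the normal subgroup $K_w\subset G_w$. This subgroup acts trivially on the normal line of each $E_i$ through $w$. Therefore $N\subset T_w^0$, and
\[
T^0_w=(T^0_w\cap T_wZ)\oplus N .
\]
In particular $Z$ is transversal to every intersection of the $E_i$.

Let $W'$ be the blow-up of $W$ along $Z$. We equip it with the preimages of $E_1,\dots,E_m$ and with the preimage $E_{m+1}$ of $Z$. By transversality these divisors are smooth and have normal crossings. Along a component of $Z$ of codimension one, the only effect is to add that component to $E_{m+1}$.

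Nothing changes away from $Z$. A point $w'$ over $w\in Z$ is a line $\ell\subset N$, and as representations of $G_{w'}$ we have
\begin{gather*}
L_i|_{w'}=L_i|_w\quad(i\le m),\qquad L_{m+1}|_{w'}=\ell,\\
T^0_{w'}\simeq(T^0_w\cap T_wZ)\oplus\bigl(\ell^{-1}\otimes N/\ell\bigr).
\end{gather*}
So an eigenvalue of $g\in G_{w'}$ on $T^0_w$ is an eigenvalue on $T^0_{w'}$, or the eigenvalue on $L_{m+1}|_{w'}$, or a product of one of each. This proves $(\ast)$ for $W'$.

The group $K_{w'}$ consists of the elements of $K_w$ which fix $\ell$ pointwise. It is a proper subgroup, because $K_w$ has no nonzero invariants in $N$. So $c$ decreases, and after finitely many steps $c=1$. This is (a).

Finally, by $(\ast)$ each angle $\alpha$ of $g$ on $T_{\beta(w)}B$ is congruent modulo $\Z$ to a sum of some of the angles of $g$ on $T_w\widetilde B$, each used at most once. This sum is non-negative and $\alpha<1$, so the sum is at least $\alpha$. This is (b).
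\end{proof}

\section{Derived McKay embeddings}\label{section-main}

\subsection{Gnat-families and their transforms}

Let $G\subset\GL(V)$ be finite. Put $S=\C[V]$ and $\Lambda=S\rtimes G$. Coherent $G$-sheaves on $V$ are finitely generated left $\Lambda$-modules, and $\Lambda$ has finite global dimension. A \emph{$G$-constellation} is a $\Lambda$-module which is isomorphic to the regular representation as a representation of $G$.

\begin{definition}[\cite{Log08}]
A \emph{gnat-family} on a resolution $\pi\colon Y\to V/G$ is a coherent $G$-sheaf $\cF$ on $Y\times V$, flat over $Y$, whose fibre $\cF_{|y}$ at each point $y$ is a $G$-constellation supported on the orbit $\pi(y)$.
\end{definition}

We identify $\cF$ with its direct image on $Y$, which is a vector bundle of rank $|G|$ with a left action of $\Lambda$. The subring $S^G$ acts through $\pi$, since it does so over the free orbits. The integral transform of $\cF$ and its left adjoint are
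\[
\Phi_\cF=\rder\Gamma(Y,\cF\otimes-),\qquad
\Psi_\cF=\cF^\vee\otimes^{\mathbf L}_\Lambda- .
\]
The adjunction unit, evaluated on $\Lambda$, is the natural map $\Lambda\to\rder\Hom_Y(\cF,\cF)$. As $\Lambda$ generates $D^G(V)$, the functor $\Psi_\cF$ is fully faithful if and only if \eqref{eqn-procesi} holds.

\begin{lemma}\label{lemma-consequences}
Let a finite group $G$ act faithfully on a smooth connected quasi-projective variety $M$. Let $\Theta$ be a pure transform from $[M/G]$ to a resolution $Y$ of $M/G$.
\begin{enumerate}
\item $\Theta$ induces a fully faithful functor $D^G(M)\to D(Y)$.
\item If $M=V$ is a representation, then $\cF=\Theta(\Lambda)^\vee$ is a gnat-family and $\Psi_\cF$ is fully faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
The category $D^G(M)$ is the bounded derived category of the exact category of equivariant vector bundles. So $\Theta$ extends to it by termwise application. This gives maps
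\[
\Ext^i_{[M/G]}(\cV,\cW)\to\Ext^i_Y(\Theta\cV,\Theta\cW),
\]
while \eqref{eqn-pure} gives isomorphisms between the same groups. Both are morphisms of $\delta$-functors in $\cV$, and they agree for $i=0$. The source is effaceable, as $\cV$ is a quotient of a sufficiently negative equivariant bundle. So they agree for all $i$. Vector bundles generate $D^G(M)$, and the first claim follows.

For the second claim, $\Lambda$ is an equivariant vector bundle of rank $|G|$ on $V$, and its endomorphisms are the right multiplications by $\Lambda$. So $\cF$ is a vector bundle with a left action of $\Lambda$, in which $S^G$ acts through $\pi$. Over a general point its fibre is the regular representation. The isotypic components of $\cF$ are vector bundles, so the same holds at every point. Thus $\cF$ is a gnat-family, and \eqref{eqn-pure} with $\cV=\cW=\Lambda$ gives \eqref{eqn-procesi}.
\end{proof}

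\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{theorem-global}]
By \eqref{eqn-criterion} the group $G$ acts faithfully on $M$. By Lemma~\ref{lemma-consequences} it is enough to construct a pure transform from $[M/G]$ to a resolution of $M/G$. We do this in three steps.

\medskip
\emph{Step 1: A model satisfying the Reid--Tai condition.}
Apply Proposition~\ref{prps-largest-angle} to each $B_j$, and set
\[
\widetilde B=\widetilde B_1\times\dots\times\widetilde B_k,\qquad \widetilde M=M\times_B\widetilde B .
\]
Since $f$ is smooth, $\widetilde M$ is smooth over $\widetilde B$, and the map $\widetilde M\to M$ is projective and birational. Pull-back is a pure transform from $[M/G]$ to $[\widetilde M/G]$.

Let $g\ne1$ fix a point $\tilde x=(x,w_1,\dots,w_k)$ of $\widetilde M$. As a representation of $\langle g\rangle$, the tangent space at $\tilde x$ is $T_{f,x}\oplus\bigoplus_jT_{w_j}\widetilde B_j$. By Proposition~\ref{prps-largest-angle}(b) and \eqref{eqn-criterion},
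\[
\age(g\,|\,T_{\tilde x}\widetilde M)\ \ge\ \age(g\,|\,T_{f,x})+\sum_j\topa(g\,|\,T_{f_j(x)}B_j)\ \ge\ 1 .
\]

\medskip
\emph{Step 2: This model is a torus quotient.}
Consider on $\widetilde M$ the pull-backs of all the line bundles given by Proposition~\ref{prps-largest-angle}, together with the bundles $\cO\otimes\chi$ for all characters $\chi\colon G\to\C^*$. Suppose that $g$ fixes a point and acts trivially on the fibres of all these bundles there. Then $g\in[G,G]$, and $g$ acts trivially on $B$ by Proposition~\ref{prps-largest-angle}(a). Hence $g=1$.

Let $Q\to\widetilde M$ be the fibre product of the corresponding $\C^*$-torsors. It is a torsor under a torus $T$, and we have just shown that $G$ acts freely on it. So $P=Q/G$ is smooth, $[\widetilde M/G]=[P/T]$, and $P\to\widetilde M/G$ is a good geometric quotient.

\medskip
\emph{Step 3: The resolution.}
By Steps 1 and 2, Theorem~\ref{theorem-torus} gives a resolution $Y\to\widetilde M/G$ and a pure transform from $[\widetilde M/G]$ to $Y$. We compose it with the pull-back of Step 1.
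\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-main}]
Take $k=1$, and let $f\colon V\to U$ be the projection. Let $g\ne1$. If $U'=U^\vee$, then $g$ has a nonzero angle $\alpha$ on $U$ and the angle $1-\alpha$ on $U'$, so
\[
\topa(g\,|\,U)+\age(g\,|\,U')\ge\alpha+(1-\alpha)=1 .
\]
If $U'$ is faithful with trivial determinant, then $\age(g\,|\,U')$ is a positive integer. In both cases \eqref{eqn-criterion} holds.

The preceding proof gives a pure transform from $[V/G]$ to a resolution $Y$, and Lemma~\ref{lemma-consequences} gives the family $\cF$. A fully faithful functor with right adjoint $\Phi_\cF$ yields the stated semiorthogonal decomposition. Finally, \eqref{eqn-procesi} is preserved by pull-back to any resolution dominating $Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-cases}]
As in the last proof, it suffices to find a linear projection which satisfies the hypotheses of Theorem~\ref{theorem-global}.

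In the first case, choose one representation from each set $\{\rho,\rho^\vee\}$ of irreducible constituents of $V$, and let $U$ be their direct sum. It is faithful. A constituent of orthogonal type has even multiplicity in a symplectic representation, and one of symplectic type has multiplicity at least two by assumption. So $V\simeq U\oplus U^\vee\oplus U''$ for some $U''$, and the projection to $U$ satisfies \eqref{eqn-criterion}. A group of odd order has no nontrivial self-dual irreducible representations, so for it the assumption is automatic.

In the second case, let $U$ be one nontrivial constituent. Both $U$ and its complement are faithful with trivial determinant, and Theorem~\ref{theorem-main} applies.

In the third case take $k=0$.
\end{proof}

\subsection{The Reid--Tai condition and the crepant locus}

In this subsection $G\subset\GL(V)$ is any finite group, $\pi\colon Y\to X=V/G$ is a resolution, and $\cF$ is a gnat-family on $Y$ such that $\Psi_\cF$ is fully faithful. Let $n=\dim V$ and let $\eta$ be a nonzero constant $n$-form on $V$.

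\begin{proposition}\label{prps-necessity}
We have $\age(g)\ge1$ for every $g\ne1$ in $G$.
\end{proposition}

\begin{proof}
By \eqref{eqn-procesi} we have $\rder\pi_*\sEnd(\cF)=\Lambda$. Grothendieck duality gives
\[
\Hom_Y(\sEnd(\cF),\omega_Y)=\Hom_{S^G}(\Lambda,\omega_X),\qquad\omega_X=(S\eta)^G,
\]
compatibly with restriction to the generic point. The generic fibre of $\cF$ is the field $\C(V)$ with its natural action of $\Lambda$.

Write $\eta=\varphi\,\eta_0$, where $\varphi\in\C(V)$ and $\eta_0$ is a rational $n$-form on $X$. For $a=\sum_ga_gg\in\Lambda$, the trace over $\C(X)$ satisfies
\[
\tr(\varphi a)\,\eta_0=\sum_{\gamma\in G}\gamma(a_1\eta)\ \in\ \omega_X .
\]
So the functional $a\mapsto\tr(\varphi a)\eta_0$ extends to a map $\sEnd(\cF)\to\omega_Y$. The trace pairing on $\sEnd(\cF)$ is perfect, so $\varphi\otimes\eta_0$ is a regular section of $\sEnd(\cF)\otimes\omega_Y$. Its determinant
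\[
\prod_{\gamma\in G}\gamma(\eta)=\pm\,\eta^{\otimes|G|}
\]
is then a regular pluricanonical form on $Y$.

If $G$ contained a pseudo-reflection, this form would have a pole along the branch divisor. So $G$ contains none, the form generates $\cO_X(|G|K_X)$, and $X$ has canonical singularities. The claim is now the Reid--Tai criterion (\cite{Rei87}, \S4).
\end{proof}

Suppose now that $G\subset\SL(V)$. Then $\eta$ defines a regular section of $\omega_Y$. Let $Y^\circ\subset Y$ be the open set where it does not vanish. It meets every crepant exceptional divisor, and these divisors correspond to the conjugacy classes of age one \cite{IR96}. The argument below is that of Kawatani and Okawa \cite{KO15}.

\begin{proposition}\label{prps-crepant-locus}
For $y\in Y^\circ$ and any $y'\in Y$, the functor $\Phi_\cF$ induces isomorphisms
\[
\Ext^i_Y(\cO_y,\cO_{y'})\xrightarrow{\ \sim\ }\Ext^i_\Lambda(\cF_{|y},\cF_{|y'})\qquad(i\in\Z).
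\]
In particular $\cF_{|y}$ has only scalar endomorphisms, it is orthogonal in all degrees to the other members of $\cF$, and the Kodaira--Spencer map at $y$ is an isomorphism.
\end{proposition}

\begin{proof}
Complete the adjunction counit to a triangle $b\to\cO_y\to a\to b[1]$, where $b=\Psi_\cF(\cF_{|y})$. It suffices to show that $a=0$.

We have $\Phi_\cF(a)=0$, so $\rder\Hom(b,a)=0$. Both $a$ and $b$ are supported on a fibre of $\pi$, so Serre duality gives $\Hom(a,b\otimes\omega_Y[1])=0$. Thus multiplication by $\eta$ kills the map $a\to b[1]$, and the triangle splits on $Y^\circ$. Since $\cO_y$ is indecomposable, one of $a$ and $b$ vanishes on $Y^\circ$. It is not $b$, because $\Hom(b,\cO_y)=\End(\cF_{|y})\ne0$.

So $a$ vanishes near $y$, and the map $\cO_y\to a$ is zero. Then $a[-1]$ is a direct summand of $b$, and $\rder\Hom(b,a)=0$ forces $a=0$.
\end{proof}

\section{A non-abelian example}\label{section-example}

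We run the construction in a small case where there is no crepant resolution.

\subsection{The group}

Let $G$ be the quaternion group of order $8$, let $U$ be its two-dimensional irreducible representation, and let $V=U\oplus U^\vee$. Every nontrivial element has age $2$ and fixes only the origin. So $V/G$ is an isolated terminal quotient singularity, and it has no crepant resolution. Let $g_1,g_2,g_3$ generate the three cyclic subgroups of order $4$, and let $\chi_j$ be the character with kernel $\langle g_j\rangle$.

\subsection{The resolution}

The process of Proposition~\ref{prps-largest-angle} stops after one step, the blow-up $\widetilde U\to U$ of the origin. Let $E$ be the exceptional curve. On $\widetilde M=\widetilde U\times U^\vee$ the points with nontrivial stabiliser form the curve $E\times0$. The stabiliser is $\{\pm1\}$, except on three orbits where it is one of the groups $\langle g_j\rangle$. Listing the normal to $E$, the tangent to $E$, and $U^\vee$ in this order, the angles are
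\[
\tfrac12(1,0,1,1)\ \text{ for }-1,\qquad
\tfrac14(1,2,1,3)\ \text{ and }\ \tfrac14(3,2,3,1)\ \text{ for }g_j^{\pm1}.
\]
The ages are $\frac32$, $\frac74$ and $\frac94$, so we first blow up the sector of $-1$. The exceptional divisor $D_0$ is a $\mathbb{P}^2$-bundle over a projective line with three orbifold points of order $2$.

In each of the three special fibres an involution fixes a line and a point. Its angles are $\frac12(0,1,1,1)$ along the line and $\frac12(1,1,1,1)$ at the point. These six sectors are disjoint, and there are no others. Blowing them up produces divisors $D_j$ over the lines and $D_j'$ over the points, and leaves no stabilisers. The result is the resolution $Y$.

\subsection{The family}

Write $\cP_\rho=\Theta(\cO_V\otimes\rho)$. As a vector bundle, $\cF^\vee$ is the direct sum of the $\cP_\rho$ with multiplicities $\dim\rho$.

The first rounding leaves the four characters unchanged and multiplies both generators of $\cO\otimes U$ by $u$. Along $D_j$ and $D_j'$ the rounding affects $\chi_i$ exactly when $i\ne j$. It also affects exactly one of the two local generators of the rank two bundle. Hence the trivial character gives $\cO_Y$, and
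\[
\cP_{\chi_i}^{\otimes2}\simeq\cO_Y\Bigl(-\sum_{j\ne i}(D_j+D_j')\Bigr),\qquad
\det\cP_U\simeq\cO_Y\Bigl(-D_0-\sum_j(D_j+D_j')\Bigr).
\]
By Theorem~\ref{theorem-main} these five bundles generate a copy of $D^G(V)$ in $D(Y)$.

\subsection{The role of the second summand}\label{subsection-second-summand}

In this example $-1$ has age $\frac12$ on $\widetilde U$, and it is $U^\vee$ that restores the Reid--Tai condition. The failure on $\widetilde U$ need not come from a reflection. Let $G\subset\SL_3(\C)$ be the group of order $21$ generated by the cyclic permutation of coordinates and by the diagonal element $g$ with angles $\frac17(1,2,4)$. On the blow-up of the origin, $g$ has an isolated fixed point with angles $\frac17(1,1,3)$.

The age there is $\frac57$. This is at least $\topa(g)=\frac47$, in agreement with Proposition~\ref{prps-largest-angle}, but it is less than $1$, so Theorem~\ref{theorem-torus} does not apply near that point. An extension of Theorem~\ref{theorem-main} to all finite subgroups of $\SL(V)$ will therefore need a different first step.

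\end{document}
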